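\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amssymb}

\title[Simple masas and tight factors]{Simple masas, tight factors and the values of the Puk\'anszky invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{46L10, 46L36, 22D25}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bb}[1]{{\mathbb{#1}}}
\newcommand{\fk}[1]{{\mathfrak{#1}}}
\newcommand{\cl}[1]{{\mathcal{#1}}}
\newcommand{\tto}{{\mathrm{II}_1}}
\newcommand{\vn}{{\mathrm{VN}}}
\newcommand{\op}{{\mathrm{op}}}
\newcommand{\Puk}{\operatorname{Puk}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\vtimes}{\mathbin{\overline\otimes}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{abstract}
Every separable McDuff $\tto$ factor contains a simple masa, and therefore a masa with any prescribed Puk\'anszky invariant. The proof rests on a local characterization of the factors which are tight in the sense of Popa. This shows that a factor is tight if it has property Gamma or a Cartan subalgebra, and gives tight factors arising from lattices with property $T$. In a factor which is not tight, such as a free group factor, the Puk\'anszky invariants are exactly the sets which contain $\infty$.
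\end{abstract}

\maketitle

\section{Introduction}

A maximal abelian $\star$-subalgebra (masa) $A$ of a $\tto$ factor $M$ is {\it simple} if the left and right multiplications by $A$ generate a maximal abelian subalgebra of $B(L^2(M))$. The factor $M$ is {\it McDuff} if $M\cong M\vtimes R$, where $R$ is the hyperfinite $\tto$ factor. Throughout, factors have separable predual, subalgebras contain the identity, and $\tau$ is the normalized trace. The first main result is the following.

\begin{theorem}\label{simple}
Every McDuff factor $M$ contains a simple masa. Consequently each nonempty subset of $\bb N\cup\{\infty\}$ is the Puk\'anszky invariant of a masa in $M$.
\end{theorem}

This applies, for example, to $\vn(\bb F_2)\vtimes R$, which has no Cartan subalgebra \cite{OP}. It will be deduced from a result on pairs of hyperfinite subalgebras.

If $P,Q$ are von Neumann subalgebras of $M$, then $P\otimes Q^\op$ acts on $L^2(M)$ by $(a\otimes b)\xi=a\xi b$. Following S. Popa \cite{P3}, call $M$ {\it tight} if it has hyperfinite subfactors $R_0,R_1$ for which this action is irreducible. At the other extreme is the {\it coarse} bimodule $L^2(P)\otimes L^2(Q)$. Say that a $\tto$ factor $N$ is {\it sparse} if, for each finite set $F\subset L^2(N)$ and each $\eps>0$, there are finite dimensional subalgebras $P,Q\subset N$ and a projection $E\in P\otimes Q^\op$ such that
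$$(\tau\otimes\tau)(E)<\eps\qquad\text{and}\qquad \|E\xi-\xi\|_2<\eps\quad(\xi\in F).$$

\begin{theorem}\label{tight}
The following conditions on a $\tto$ factor $M$ are equivalent.
\begin{itemize}
\item[(a)] $M$ is tight.
\item[(b)] There are hyperfinite von Neumann subalgebras $P,Q\subset M$ such that the $P$-$Q$ bimodule $L^2(M)$ is disjoint from the coarse bimodule.
\item[(c)] The factor $pMp$ is sparse whenever $p\in M$ is a projection of trace $1/k$, $k\in\bb N$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{examples}
A $\tto$ factor $M$ is tight in each of the following cases.
\begin{itemize}
\item[(1)] $M$ has property Gamma.
\item[(2)] $M$ has a diffuse amenable quasi-regular subalgebra, for example a Cartan subalgebra.
\item[(3)] $M=\vn(\mathrm{PSL}_n(\cl O))$, where $n\ge2$ and $\cl O$ is the ring of integers of a number field with infinitely many units.
\end{itemize}
\end{corollary}

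The groups in (3) are lattices in semisimple Lie groups, and they have property $T$ if $n\ge3$.

We now recall the Puk\'anszky invariant. Given a masa $A\subset M$, let $\fk B$ be the abelian von Neumann algebra generated by $A\otimes A^\op$ on $L^2(M)$, and let $e_A$ be the projection onto $L^2(A)$. Then $\Puk(A)$ is the set of those $n\in\bb N\cup\{\infty\}$ for which $\fk B'(1-e_A)$ has a summand of type $\mathrm I_n$. Thus $A$ is simple exactly when $\Puk(A)=\{1\}$.

In $R$, all sets containing $1$ were obtained in \cite{NS}, and all sets containing $\infty$ in \cite{DSS}. S. White \cite{Wh} obtained every nonempty set in a McDuff factor, under the hypothesis that the factor has a simple masa. Without this hypothesis he obtained the sets containing $\infty$. Theorem \ref{simple} shows that the hypothesis always holds. Simple masas were previously known to exist in factors with a Cartan subalgebra, in inductive limits of such factors \cite{P1}, and in the strongly solid factors of \cite{KV}, among others. A free group factor has no simple masa \cite{Ge}, and indeed the invariant of each of its masas is unbounded or contains $\infty$ \cite{Dyk}. All sets containing $\infty$ do occur there \cite{DSS}. Robertson and Steger \cite{RS} produced the value $\{\infty\}$ in factors of uniform lattices and asked whether it occurs in every $\tto$ factor. Popa \cite{P2} proved that it does. This leaves the full form of their question.
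\begin{itemize}
\item[$\bullet$] Which sets are Puk\'anszky invariants in every $\tto$ factor, and which further sets occur in a given factor?
\end{itemize}

Theorem \ref{simple} answers the second part for McDuff factors. The next result answers it for all factors which are not tight, and settles the first part.

\begin{theorem}\label{values}
Let $M$ be a $\tto$ factor. Each subset of $\bb N\cup\{\infty\}$ containing $\infty$ is the Puk\'anszky invariant of a masa in $M$. If $M$ is not tight, then no other set occurs. This is the case for the free group factors, and for every factor with positive $1$-bounded entropy.
\end{theorem}

In particular, a set occurs in every $\tto$ factor if and only if it contains $\infty$. The first assertion of Theorem \ref{values} is a routine combination of \cite{P2} and \cite{Wh}. The new point is the second.

Tightness strengthens the thinness properties of Ge and Popa \cite{GP}. Popa \cite{P2,P3} conjectured that $M$ is tight if all its amplifications are singly generated, and stated a weaker conjecture whose conclusion is (b) for a pair of subfactors. He gave examples of tight factors coming from crossed products and from symmetric enveloping algebras. Theorem \ref{tight} shows that the weak and strong conclusions are equivalent for every $M$, and Corollary \ref{examples} proves the conjecture for factors with property Gamma or a Cartan subalgebra. The solution of the generator problem announced in \cite{OA} would make the free group factors counterexamples to the general conjecture. Nothing below depends on that announcement.

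Several ingredients are due to others. The inductive constructions follow the method of \cite{P1,P2}, and sparseness is close to the local condition in \cite[Proposition 2.7]{P3}. Lemma \ref{mixing} is the mean value property proved by Das and Peterson \cite{DP}; Popa suggested in \cite[Section 6]{P3} that this property should lead to tight pairs. Lemma \ref{sampling} is a second moment estimate of the kind used for decoupling in quantum information theory \cite{HHWY}. Lemma \ref{vaidman} is L. Vaidman's scheme for measuring nonlocal observables \cite{Va}. Proofs of all three lemmas are included. The main new step is Proposition \ref{gain}, which converts an average over arbitrary unitaries into an average over a single pair of matrix algebras.

\bigskip

\section{A local criterion for tightness}

In this section we prove the implication (c)$\Rightarrow$(a) of Theorem \ref{tight}.

Let $N$ be a $\tto$ factor. A {\it matrix subalgebra of size $k$} is a subalgebra isomorphic to $M_k(\bb C)$. For $\xi,\eta\in L^2(N)$, define the functional $\omega_{\xi,\eta}(T)=\langle T\xi,\eta\rangle$ on $B(L^2(N))$. If $B,C$ are matrix subalgebras and $\omega$ is a normal functional on $B(L^2(N))$, write $\|\omega\|_{B,C}$ for the norm of the restriction of $\omega$ to the commutant of $B\otimes C^\op$. The aim is to make this norm small whenever $\omega(1)=0$.

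Suppose that $B$ and $C$ have the same size $k$. There is a unitary $w\in N$ with $w^*Cw=B$. The map $\xi\mapsto\xi w$ commutes with left multiplications and carries the right action of $C$ to that of $B$. It therefore allows us to assume that $C=B$. In that case $N=B\otimes N_0$, where $N_0=B'\cap N$, and the commutant of $B\otimes B^\op$ is $1\otimes B(L^2(N_0))$. Writing $x=\sum e_{ij}\otimes x_{ij}$ in terms of matrix units of $B$, we have
\begin{equation}\label{entries}
\omega_{x,y}(1\otimes T)=\frac1k\sum_{i,j}\omega_{x_{ij},y_{ij}}(T).
\end{equation}

\begin{lemma}\label{matrix}
In the definition of a sparse factor, $P$ and $Q$ may be taken to be matrix subalgebras of the same size, and this size may be taken to be divisible by any given integer.
\end{lemma}

\begin{proof}
By slightly shrinking a minimal projection in each simple summand of $P$, we find a projection $z\in P'\cap N$, arbitrarily close to $1$ in $\|\cdot\|_2$, such that the minimal projections of $Pz$ have rational traces. Choose $z'$ for $Q$ in the same way. If $k$ is a multiple of all the denominators, then $Pz$ and $Qz'$ lie in matrix subalgebras of size $k$. Replace $E$ by $E(z\otimes z')$.
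\end{proof}

The next result is due to Das and Peterson \cite{DP}. The proof follows the classical argument that bounded biharmonic functions on a group are constant \cite{Kai}.

\begin{lemma}\label{mixing}
Let $\omega$ be a normal functional on $B(L^2(N))$ with $\omega(1)=0$, and let $\eta>0$. There are unitaries $u_1,\dots,u_K,v_1,\dots,v_K\in N$ such that, with $U_{ab}\,\xi=u_a\xi v_b$,
$$\Big\|\frac1{K^2}\sum_{a,b}\omega(U_{ab}^*\,\cdot\,U_{ab})\Big\|<\eta.$$
\end{lemma}

\begin{proof}
Let $G$ be a countable $\|\cdot\|_2$-dense subgroup of the unitary group of $N$, and let $\mu$ be a probability measure on $G$ with full support. Define commuting normal maps $\Phi,\Psi$ on $B(L^2(N))$ by
$$\Phi(T)\xi=\sum_h\mu(h)\,h^*\,T(h\xi),\qquad \Psi(T)\xi=\sum_h\mu(h)\,T(\xi h)\,h^*.$$
We claim that an operator $T$ fixed by both maps is a scalar. For $g\in G$ put
$$D(g)=\sum_h\mu(h)\,\|T(gh)h^*-T(g)\|_2^2=\sum_h\mu(h)\|T(gh)\|_2^2-\|T(g)\|_2^2,$$
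where the second equality holds because $\Psi(T)=T$. Summing a telescoping series gives $\sum_{n\ge0}\int D\,d\mu^{*n}\le\|T\|^2$. On the other hand, since $\Phi(T)=T$, each function $f(g)=g^*(T(gh)h^*-T(g))$ satisfies $f(g)=\sum_{h'}\mu(h')f(h'g)$. By convexity, $D(1)\le\int D\,d\mu^{*n}$ for every $n$. Hence $D(1)=0$, that is, $T(h)=T(1)h$ for all $h\in G$. It follows that $T$ commutes with right multiplications, so it is left multiplication by some $a\in N$. Now $a=\sum\mu(h)h^*ah$, and strict convexity of $\|\cdot\|_2$ shows that $a$ is central. This proves the claim.

Let $\Phi_n,\Psi_n$ be the Ces\`aro means of the powers of $\Phi,\Psi$. For any contractions $T_n$, each weak$^*$ cluster point of the sequence $\Phi_n\Psi_n(T_n)$ is fixed by $\Phi$ and $\Psi$, and is therefore annihilated by $\omega$. Thus $\|\omega\circ\Phi_n\Psi_n\|\to0$. Fix a large $n$, and approximate the two averaging measures in total variation by finitely supported measures with rational weights.
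\end{proof}

Let $B$ be a matrix subalgebra of size $k\ge2$. By a {\it random projection of trace $t$ in $B$} we mean a random variable $p$ which takes finitely many values, all projections of trace $t$ in $B$, and which has the same first and second moments as a Haar distributed projection of that trace. If $tk$ is an integer, such a variable exists by Carath\'eodory's theorem. Denoting expectation by $\bb E$, we have $\bb E\,p=t1$. Moreover, for any linear map $L$ from $B$ to a Hilbert space,
\begin{equation}\label{variance}
\bb E\,\|L(p-t)\|^2\le\frac1k\sum_{a,b}\|L(e_{ab})\|^2.
\end{equation}
Indeed the unitary group acts irreducibly on the matrices of trace zero, so the covariance of $p-t$ on that space is the scalar $kt(1-t)/(k^2-1)\le 1/k$.

\begin{lemma}\label{sampling}
Let $B,C\subset N$ be matrix subalgebras of size $k\ge2$, and let $E\in B\otimes C^\op$ be a projection of trace less than $\eps<1$. Let $x,y\in N$ be contractions with $\|Ey-y\|_2<\eps$. If $p\in B$ and $q\in C$ are independent random projections of traces $t$ and $s$, then
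$$\bb E\,\|\omega_{pxq,y}-ts\,\omega_{x,y}\|_{B,C}\le4\sqrt\eps.$$
\end{lemma}

\begin{proof}
We have $pxq-tsx=(p-t)xq+tx(q-s)$, and $xq$ is a contraction independent of $p$. By symmetry between left and right, it is therefore enough to show that
\begin{equation}\label{oneside}
\bb E\,\|\omega_{(p-t)x,y}\|_{B,C}\le2\sqrt\eps
\end{equation}
for every contraction $x$. Assume that $C=B$. By (\ref{entries}), $\|\omega_{z,y}\|_{B,B}$ is the trace norm of the operator
$$\theta(z)=\frac1k\sum_{i,j}\langle\,\cdot\,,y_{ij}\rangle z_{ij}$$
on $L^2(N_0)$. As an operator on $L^2(B)$, the projection $E$ has rank less than $\eps k^2$. Hence $Ey\in L^2(B)\otimes H$ for a subspace $H\subset L^2(N_0)$ of dimension less than $\eps k^2$, and $y$ is within $\eps$ of $L^2(B)\otimes H$. Splitting $\theta(z)$ into its restrictions to $H$ and $H^\perp$ gives
\begin{equation}\label{rank}
\|\omega_{z,y}\|_{B,B}\le k\sqrt\eps\,\|\theta(z)\|_{\mathrm{HS}}+\eps\|z\|_2.
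\end{equation}
Next, $\theta(e_{ab}x)=k^{-1}\sum_j\langle\,\cdot\,,y_{aj}\rangle x_{bj}$. The matrices $G=(\mathrm{id}\otimes\tau)(x^*x)$ and $G'=(\mathrm{id}\otimes\tau)(y^*y)$ are positive contractions in $M_k(\bb C)$, and
$$\sum_{a,b}\|\theta(e_{ab}x)\|_{\mathrm{HS}}^2=\frac1{k^2}\sum_{j,j'}G_{j'j}G'_{jj'}=\frac{\Tr(GG')}{k^2}\le\frac1k.$$
By (\ref{variance}), $\bb E\,\|\theta((p-t)x)\|_{\mathrm{HS}}^2\le k^{-2}$. Together with (\ref{rank}), this proves (\ref{oneside}).
\end{proof}

Call a functional $\omega$ {\it admissible} if $\omega(1)=0$ and $\omega=\sum_{l=1}^r\omega_{x_l,y_l}$, where $x_l,y_l\in N$ and each of the four operators
$$\sum_lx_lx_l^*,\qquad\sum_lx_l^*x_l,\qquad\sum_ly_ly_l^*,\qquad\sum_ly_l^*y_l$$
is at most $1$. The essential feature of the next estimate is that its constants depend on neither $N$ nor $\omega$.

\begin{proposition}\label{gain}
Let $N$ be sparse, let $\omega$ be admissible, and let $\delta=1/n$ for an integer $n\ge4$. There are matrix subalgebras $B_1,C_1\subset N$ of the same size such that
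$$\|\omega\|_{B_1,C_1}\le\Big(1-\frac{\delta^3}2\Big)\|\omega\|+10\,\delta^{7/2}.$$
\end{proposition}

\begin{proof}
Write $\omega=\sum_{l=1}^r\omega_{x_l,y_l}$ as above. Choose $u_a,v_b$ $(1\le a,b\le K)$ by Lemma \ref{mixing}, with $\eta=\delta^{1/2}$. Choose $\eps>0$ with $4rK^2\sqrt\eps\le\delta^{7/2}$. By Lemma \ref{matrix} there are matrix subalgebras $B,C$ of the same size, divisible by $Kn^2$, and a projection $E\in B\otimes C^\op$ of trace less than $\eps$ which moves each of the vectors $u_ay_lv_b$ by less than $\eps$.

Put $t=\delta^2/K$ and $s=\delta/K$. Fix mutually orthogonal projections $e_1,\dots,e_K\in B$ of trace $t$, with sum $e$, and mutually orthogonal projections $f_1,\dots,f_K\in C$ of trace $s$, with sum $f$. Let $p_1,\dots,p_K\in B$ and $q_1,\dots,q_K\in C$ be independent random projections, of traces $t$ and $s$ respectively. Choose partial isometries $g_a\in B$ and $h_b\in C$, depending only on $p_a$ and $q_b$ respectively, with
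$$g_a^*g_a=p_a,\quad g_ag_a^*=e_a,\qquad h_bh_b^*=q_b,\quad h_b^*h_b=f_b.$$
Define
$$X=\sum_ag_au_a,\qquad Y=\sum_bv_bh_b.$$

{\it Step 1: $X$ and $Y$ are close to partial isometries.} The operator $X^*X=\sum_au_a^*p_au_a$ is a sum of $K$ independent projections, each with mean $t1$. Therefore
\begin{equation}\label{moments}
\bb E\,X^*X=\delta^2,\qquad\bb E\,(X^*X)^2=Kt+K(K-1)t^2\le\delta^2+\delta^4.
\end{equation}
Write $X=(XX^*)^{1/2}W$, where $W\in N$ is a unitary depending only on the $p_a$. Since $X=eX$, and $|1-\sqrt\lambda|\le|1-\lambda|$ for $\lambda\ge0$,
$$\|eW-X\|_2^2\le\|e-XX^*\|_2^2=\tau(e)-2\tau(X^*X)+\tau((X^*X)^2).$$
Also $W^*eW$ dominates the support projection of $X^*X$, which in turn dominates $2X^*X-(X^*X)^2$. It follows from (\ref{moments}) that
\begin{equation}\label{left}
\bb E\,\|eW-X\|_2^2\le\delta^4,\qquad\bb E\,W^*eW\ge\delta^2-\delta^4.
\end{equation}
In the same way $Y=V(Y^*Y)^{1/2}$, where the unitary $V$ depends only on the $q_b$, and
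\begin{equation}\label{right}
\bb E\,YY^*=\delta,\qquad\bb E\,\|Vf-Y\|_2^2\le\delta^2,\qquad\bb E\,VfV^*\ge\delta-\delta^2.
\end{equation}

Put $B_1=W^*BW$ and $C_1=VCV^*$. Let $U\xi=W\xi V$ and $\Pi\xi=e\xi f$. Then $\|\omega\|_{B_1,C_1}=\|\omega(U^*\cdot U)\|_{B,C}$. Since $\Pi\in B\otimes C^\op$, the functional $\omega(U^*\cdot U)$ agrees on the commutant of $B\otimes C^\op$ with $\omega_1+\omega_2$, where
$$\omega_1(T)=\omega(U^*\Pi T\Pi U),\qquad\omega_2(T)=\omega(U^*(1-\Pi)T(1-\Pi)U).$$

{\it Step 2: the estimate for $\omega_2$.} We have $U^*\Pi U=W^*eW\otimes VfV^*$, and the two factors are independent. By (\ref{left}) and (\ref{right}),
$$\bb E\,U^*\Pi U\ge(\delta^2-\delta^4)(\delta-\delta^2)\ge\delta^3/2.$$
Write $\omega=\sum_m\omega_{\xi_m,\eta_m}$, with $\sum\|\xi_m\|_2^2=\sum\|\eta_m\|_2^2=\|\omega\|$. Then
\begin{equation}\label{outside}
\bb E\,\|\omega_2\|\le\frac12\,\bb E\sum_m\big(\|(1-\Pi)U\xi_m\|_2^2+\|(1-\Pi)U\eta_m\|_2^2\big)\le\Big(1-\frac{\delta^3}2\Big)\|\omega\|.
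\end{equation}

{\it Step 3: the estimate for $\omega_1$.} For a random family $z=(z_l)$, write $[z]=(\bb E\sum_l\|z_l\|_2^2)^{1/2}$. We have
$$eWx_lVf-Xx_lY=(eW-X)x_lVf+Xx_l(Vf-Y).$$
Since $\sum x_lx_l^*\le1$, the first family on the right has $[\,\cdot\,]\le\delta^2$, by (\ref{left}). For the second, average first over the $p_a$, using $\bb E\,X^*X=\delta^2$, and then use $\sum x_l^*x_l\le1$ and (\ref{right}). This also gives $[\,\cdot\,]\le\delta^2$. Thus
$$[(eWx_lVf-Xx_lY)]\le2\delta^2,\qquad[(Xx_lY)]\le\delta^{3/2},$$
where the last bound follows from $\bb E\,X^*X=\delta^2$ and $\bb E\,YY^*=\delta$. The same bounds hold for $(y_l)$. Put $\omega_3=\sum_l\omega_{Xx_lY,\,Xy_lY}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{compare}
\bb E\,\|\omega_1-\omega_3\|\le4\delta^{7/2}+4\delta^4\le8\delta^{7/2}.
\end{equation}
Now $g_{a'}^*g_a$ is $p_a$ if $a'=a$ and $0$ otherwise, and similarly for $h_bh_{b'}^*$. Hence, on the commutant of $B\otimes C^\op$,
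$$\omega_3=\sum_{l,a,b}\omega_{p_au_ax_lv_bq_b,\;u_ay_lv_b}.$$
Apply Lemma \ref{sampling} to each of these $rK^2$ terms. Since $tsK^2=\delta^3$, we obtain
\begin{equation}\label{inside}
\bb E\,\|\omega_3\|_{B,C}\le ts\Big\|\sum_{a,b}\omega(U_{ab}^*\,\cdot\,U_{ab})\Big\|+4rK^2\sqrt\eps\le2\delta^{7/2}.
\end{equation}

Adding (\ref{outside}), (\ref{compare}) and (\ref{inside}) shows that the required inequality holds on average. It therefore holds for some value of the random projections.
\end{proof}

\begin{proof}[Proof of {\rm(c)$\Rightarrow$(a)} in Theorem \ref{tight}]
Let $\omega$ be an admissible functional for $M$, and let $B,C\subset M$ be matrix subalgebras of size $k$. We may assume that $C=B$, because right multiplication by a unitary preserves admissibility. By (c), the factor $N_0=B'\cap M$ is sparse. By (\ref{entries}), the restriction of $\omega$ to $B(L^2(N_0))$ is again admissible, since for example $k^{-1}\sum_{i,j}x_{ij}x_{ij}^*$ is the conditional expectation of $xx^*$ onto $N_0$. Apply Proposition \ref{gain} to this restriction, and tensor the resulting algebras with $B$. This gives matrix subalgebras $\tilde B\supset B$ and $\tilde C\supset C$, of the same size, with
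$$\|\omega\|_{\tilde B,\tilde C}\le\Big(1-\frac{\delta^3}2\Big)\|\omega\|_{B,C}+10\,\delta^{7/2}.$$
After finitely many repetitions the norm is less than $21\sqrt\delta$. As $\delta$ is arbitrarily small, $\|\omega\|_{B,C}$ can be made arbitrarily small by enlarging $B$ and $C$.

Choose a countable $\|\cdot\|_2$-dense subset of the unit ball of $M$, and a sequence $(x_n,y_n)$ in which each pair from this subset occurs infinitely often. The functionals
$$\omega_n=\tfrac12\big(\omega_{x_n,y_n}-\langle x_n,y_n\rangle\,\omega_{1,1}\big)$$
are admissible. By induction there are increasing sequences of matrix subalgebras $B_n,C_n$, of sizes tending to infinity, with $\|\omega_n\|_{B_n,C_n}<1/n$. They generate hyperfinite $\tto$ factors $R_0,R_1$. If $T$ commutes with $R_0\otimes R_1^\op$, then $\langle Tx,y\rangle=\langle x,y\rangle\langle T1,1\rangle$ for all $x,y$ in the dense subset. Thus $T$ is a scalar, and $M$ is tight.
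\end{proof}

\bigskip

\section{Examples of tight factors}

Let $P,Q$ be von Neumann subalgebras of a $\tto$ factor $N$. Write $L^2(N)=H_c\oplus H_s$, where $H_s$ is the largest $P$-$Q$ subbimodule which is disjoint from the coarse bimodule. The action of $P\otimes Q^\op$ on $H_c$ extends to a normal representation of $P\vtimes Q^\op$. We call $H_c$ the {\it coarse part}.

\begin{lemma}\label{kaplansky}
Suppose that for each finite set $F\subset L^2(N)$ and each $\eps>0$ there are hyperfinite subalgebras $P,Q\subset N$ and a projection $E_0\in P\vtimes Q^\op$, of trace less than $\eps$, which fixes the coarse part of every vector in $F$. Then $N$ is sparse.
\end{lemma}

\begin{proof}
Let $P_n,Q_n$ be increasing sequences of finite dimensional subalgebras which generate $P,Q$. Let $\cl D=\bigcup_nP_n\otimes Q_n^\op$ act on
$$H_s\oplus H_c\oplus\big(L^2(P)\otimes L^2(Q)\big).$$
The first summand is disjoint from the other two, so $\cl D''$ contains the projection $1\oplus E_0\oplus E_0$. By the Kaplansky density theorem this is a strong limit of selfadjoint contractions in $\cl D$. It is then also the strong limit of their spectral projections $E$ for the interval $[1/2,1]$. The limit fixes $F$, and $(\tau\otimes\tau)(E)=\|E(1\otimes1)\|^2$ tends to the trace of $E_0$.
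\end{proof}

\begin{proof}[End of the proof of Theorem \ref{tight}]
The commutant of the coarse bimodule of two $\tto$ factors has no minimal projection, so this bimodule has no irreducible subbimodule. Hence (a) implies (b).

Assume (b). If $e$ were a minimal projection of $P$, then $PeL^2(M)$ would span a nonzero subbimodule of a multiple of the coarse bimodule. Thus $P$ is diffuse, and so is $Q$. After conjugating $P$ and $Q$ by unitaries, we may suppose that both contain the given projection $p$. The von Neumann algebra generated by $P\otimes Q^\op$ on $L^2(M)\oplus(L^2(P)\otimes L^2(Q))$ contains $1\oplus0$. Compressing by $p\otimes p$ shows that the $pPp$-$pQp$ bimodule $L^2(pMp)$ is disjoint from the coarse bimodule. Lemma \ref{kaplansky}, with $E_0=0$, gives (c).
\end{proof}

\begin{proof}[Proof of Corollary \ref{examples}]
(1) Property Gamma passes to corners, so it is enough to show that a factor $N$ with this property is sparse. By Dixmier's theorem \cite{Dix}, for each $n$ there are mutually orthogonal projections $p_1,\dots,p_n\in N$ of trace $1/n$ which commute, as nearly as we please in $\|\cdot\|_2$, with a given finite subset of $N$. The projection $E=\sum_ip_i\otimes p_i$ has trace $1/n$ and nearly fixes that subset.

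(2) The subalgebra $P$ is hyperfinite \cite{Co}. Since $P$ is diffuse, each element of its quasi-normalizer generates a $P$-$P$ bimodule disjoint from the coarse bimodule \cite[Section 1]{Hay}. These elements are dense in $L^2(M)$, so (b) holds with $Q=P$.

(3) The group $\Gamma=\mathrm{PSL}_n(\cl O)$ has infinite conjugacy classes, since its finite index subgroups are Zariski dense in the adjoint group. Let $\Lambda<\Gamma$ be the image of the upper triangular subgroup. It is solvable, so $P=\vn(\Lambda)$ is hyperfinite.

We claim that $\Lambda\cap g\Lambda g^{-1}$ is infinite for each $g\in\mathrm{SL}_n(\cl O)$. Over the number field, write $g=bwb'$, with $b,b'$ upper triangular and $w$ monomial. For every diagonal matrix $d$, both $bdb^{-1}$ and $g^{-1}(bdb^{-1})g$ are upper triangular. Let $m$ be a common denominator for the entries of $b$ and $b^{-1}$. Then $bdb^{-1}\in\mathrm{SL}_n(\cl O)$ whenever $d\in\mathrm{SL}_n(\cl O)$ is congruent to $1$ modulo $m^2$. Infinitely many diagonal matrices satisfy this condition, because $\cl O$ has infinitely many units. This proves the claim.

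It follows that each basis vector of $\ell^2(\Gamma)$ is fixed by an infinite subgroup of $\Lambda\times\Lambda$. The coarse $P$-$P$ bimodule is the regular representation of $\Lambda\times\Lambda$, in which an infinite subgroup fixes no nonzero vector. Hence every bimodule map from $\ell^2(\Gamma)$ to the coarse bimodule vanishes, and (b) holds.
\end{proof}

One further class of tight factors is needed for Theorem \ref{values}. Passing to a small corner is also the idea behind \cite{Dyk}. Here the corner is chosen at a point of density, which may be off the diagonal.

\begin{proposition}\label{finite}
Let $A$ be a diffuse abelian subalgebra of a $\tto$ factor $M$. If $L^2(M)$ does not contain an infinite multiple of the coarse $A$-$A$ bimodule, then $M$ is tight.
\end{proposition}

\begin{proof}
Identify $A$ with $L^\infty[0,1]$, the trace being Lebesgue measure. The coarse part of $L^2(M)$ is a direct integral over $[0,1]^2$ of Hilbert spaces of dimension $m(s,t)\in\{0,1,\dots,\infty\}$. By hypothesis there is an integer $m_0$ for which the set $S=\{m\le m_0\}$ has positive measure.

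Let $N$ be a corner of $M$ of trace $1/k$, let $F\subset L^2(N)$ be finite, and let $\eps>0$. By the Lebesgue density theorem, for every large integer $l$ there are intervals $I,J$ of length $1/(kl)$ such that the proportion of $I\times J$ outside $S$ is less than $\eps/2$. Let $p,q\in A$ be the corresponding projections, and let $w\in M$ be a unitary with $wqw^*=p$. Identify $N$ with $M_l(\bb C)\otimes pMp$, and put
$$P=M_l(\bb C)\otimes Ap,\qquad Q=M_l(\bb C)\otimes w(Aq)w^*.$$
As a $P$-$Q$ bimodule, $L^2(N)\cong L^2(M_l(\bb C))\otimes pL^2(M)q$. Its coarse part is the direct integral over $I\times J$ of the spaces $\bb C^{l^2}\otimes\bb C^{m(s,t)}$, and $P\vtimes Q^\op=L^\infty(I\times J,M_{l^2}(\bb C))$ acts on the first tensor factor. The smallest projection $E_0$ in this algebra which fixes the coarse parts of the vectors in $F$ has rank at most $|F|\,m(s,t)$ at the point $(s,t)$. Its trace is therefore at most $|F|\,m_0/l^2+\eps/2$, which is less than $\eps$ for large $l$. Now apply Lemma \ref{kaplansky} and Theorem \ref{tight}.
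\end{proof}

\bigskip

\section{Simple masas in McDuff factors}

Tightness allows finitely many orthogonal vectors to be separated by projections in $B\otimes C^\op$, for suitable matrix subalgebras $B,C$. To prove Theorem \ref{simple} we must replace $B$ and $C$ by abelian algebras. This can be done after tensoring with a large matrix algebra, by the following result of Vaidman \cite{Va}.

Let $\cl X,\cl Y,\cl Z$ be finite dimensional Hilbert spaces. Put
$$\Omega_{\cl Z}=(\dim\cl Z)^{-1/2}\sum_z z\otimes\bar z\in\cl Z\otimes\overline{\cl Z},$$
where the sum is over an orthonormal basis. A {\it left} orthonormal basis $(\alpha_i)$ of $\cl X\otimes\cl Z$ and a {\it right} orthonormal basis $(\beta_j)$ of $\cl Y\otimes\overline{\cl Z}$ determine linear functionals
$$\varphi_{ij}(\psi)=\langle\psi\otimes\Omega_{\cl Z},\,\alpha_i\otimes\beta_j\rangle$$
on $\cl X\otimes\cl Y$, with the evident rearrangement of tensor factors. Note that $\sum|\varphi_{ij}(\psi)|^2=\|\psi\|^2$. Given an orthonormal basis $\cl B$ of $\cl X\otimes\cl Y$, call $(i,j)$ {\it bad} if $\varphi_{ij}$ is nonzero on at least two vectors of $\cl B$.

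\begin{lemma}\label{vaidman}
For each $\cl B$ and each $\eps>0$, the space $\cl Z$ and the left and right bases can be chosen so that
\begin{equation}\label{bad}
\sum_{(i,j)\ \mathrm{bad}}|\varphi_{ij}(\psi)|^2\le\eps\|\psi\|^2\qquad(\psi\in\cl X\otimes\cl Y).
\end{equation}
\end{lemma}

\begin{proof}
The space $\cl Z$ will be a tensor product. Then $\Omega_{\cl Z}$ is a tensor product of vectors $\Omega$, each having one leg on the left and one on the right. The bases are built in stages. Choose an orthonormal basis for some of the legs on one side, and for each of its vectors, called an {\it outcome}, choose an orthonormal basis for the remaining legs on that side. The resulting tensor products form an orthonormal basis. Thus a choice may depend on earlier outcomes on the same side, but not on those of the other side. The number $\varphi_{ij}(\psi)$ may be computed by contracting the legs in any order.

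Let $H=\bb C^d$, and let $w_\sigma$, $\sigma\in(\bb Z/d\bb Z)^2$, be the Weyl unitaries. They are monomial matrices, $w_0=1$, and the vectors $(w_\sigma\otimes1)\Omega_H$ form an orthonormal basis of $H\otimes\overline H$. Contracting the first two legs of $\psi\otimes\Omega_{\overline H}\in H\otimes\overline H\otimes H$ with $(w_\sigma\otimes1)\Omega_H$ leaves the vector $d^{-1}w_\sigma^*\psi$. We describe this by saying that one side {\it sends} a leg to the other, with outcome $\sigma$. It uses up one vector $\Omega$. If the sender rotates its basis by a unitary $u^*$ on the first leg, then the vector received is $d^{-1}w_\sigma^*u\psi$.

Suppose first that $\cl X=\bb C^d$ and $\cl Y=\bb C$. We prove by induction on $n$ that there are a space $\cl Z_n$ and a left basis, {\it both independent of $\cl B$}, such that for every $\cl B$ some right basis satisfies (\ref{bad}) with $\eps=(1-d^{-2})^n$. For $n=0$ any bases will do. Let $\cl Z_{n+1}$ be the tensor product of two $d$-dimensional spaces and of one copy $\cl Z_n^\sigma$ of $\cl Z_n$ for each $\sigma\ne0$. Let $u$ be a unitary taking $\cl B$ to the standard basis.

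The left side sends $\psi$ to the right, with outcome $\sigma$. The right side applies $u$ and sends the leg back, with outcome $\kappa$. The returned leg carries the vector
$$d^{-2}\,w_\kappa^*uw_\sigma^*\psi.$$
The remaining choices are as follows.
\begin{itemize}
\item[$\bullet$] If $\sigma=0$, the left side uses the standard basis on the returned leg. If $\sigma\ne0$, it uses the left basis of stage $n$ on the returned leg together with $\cl Z_n^\sigma$. It uses fixed bases on all its other legs.
\item[$\bullet$] For {\it every} $\sigma\ne0$, the right side uses on $\overline{\cl Z_n^\sigma}$ the right basis which stage $n$ assigns to the orthonormal basis $w_\kappa^*uw_\sigma^*\cl B$.
\end{itemize}
The left choices depend only on $\sigma$. The right choices depend only on $\kappa$ and $\cl B$. No pair with $\sigma=0$ is bad, because $w_\kappa^*u$ takes $\cl B$ to multiples of the standard basis vectors. If $\sigma\ne0$, then the unused copies of $\cl Z_n$ contribute scalar factors whose squared moduli sum to $1$. By induction, the bad pairs with given $\sigma\ne0$ and $\kappa$ contribute at most $d^{-4}(1-d^{-2})^n\|\psi\|^2$. There are $(d^2-1)d^2$ choices of $(\sigma,\kappa)$, which completes the induction.

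In general, the right side begins by sending the leg $\cl Y$ to the left, with outcome $\kappa$. Then apply the case already proved to the space $\cl X\otimes\cl Y$ and the basis $(1\otimes w_\kappa^*)\cl B$. This is permitted because only the right basis depends on $\kappa$.
\end{proof}

A {\it partition} of $M$ will mean a finite set of mutually orthogonal projections of equal trace, with sum $1$. For partitions $\cl P,\cl Q$ and vectors $\xi,\eta\in L^2(M)$, define
$$\Delta_{\cl P,\cl Q}(\xi,\eta)=\sum_{p\in\cl P,\,q\in\cl Q}\|p\xi q\wedge p\eta q\|,$$
where $\|\xi\wedge\eta\|^2=\|\xi\|_2^2\|\eta\|_2^2-|\langle\xi,\eta\rangle|^2$. Write $\Delta_{\cl P}$ for $\Delta_{\cl P,\cl P}$. This quantity is a seminorm in each variable, and is at most $\|\xi\|_2\|\eta\|_2$. It does not increase when the partitions are refined, because $(\det G)^{1/2}$ is superadditive on positive $2\times2$ matrices $G$.

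\begin{lemma}\label{mixed}
Let $M$ be a McDuff factor, let $F\subset L^2(M)$ be finite, and let $\eps>0$. There are partitions $\cl P,\cl Q$ of the same cardinality such that $\Delta_{\cl P,\cl Q}(\xi,\eta)<\eps$ for all $\xi,\eta\in F$.
\end{lemma}

\begin{proof}
After a small perturbation of $F$, we may write $M=N\vtimes R$, where $N$ is McDuff and $F\subset L^2(N)$. By bilinearity of the exterior product, it is enough to treat an orthonormal set $F=\{\xi_1,\dots,\xi_r\}$, and to obtain the bound $3\eps$ for distinct vectors of $F$.

The factor $N$ is tight, by Corollary \ref{examples}(1). Apply the Kaplansky density theorem to the operator $\sum_ss\,\langle\,\cdot\,,\xi_s\rangle\xi_s$, and take spectral projections. This gives matrix subalgebras $B,C\subset N$ of the same size $k$, and mutually orthogonal projections $E_1,\dots,E_r\in B\otimes C^\op$, such that the vectors $\zeta_s=E_s\xi_s$ satisfy $\|\zeta_s-\xi_s\|_2<\eps$. As in Section 2, assume that $C=B$ and write $N=B\otimes N_0$.

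Identify $L^2(B)$ with $\cl X\otimes\cl Y$, where $\cl X=\bb C^k$ carries the left action and $\cl Y=\overline{\bb C^k}$ carries the right action. Let $\cl B$ be an orthonormal basis of joint eigenvectors for the $E_s$, and apply Lemma \ref{vaidman}. Realize $D=B(\cl Z)$ as a matrix subalgebra of $R$. Then $1\in L^2(D)$ is the vector $\Omega_{\cl Z}$. The left and right bases correspond to partitions $\cl P=(p_i)$ and $\cl Q=(q_j)$ by minimal projections of $B\otimes D$, and for $\zeta\in L^2(N)=L^2(B)\otimes L^2(N_0)$,
$$\|p_i\zeta q_j\|_2=\|(\varphi_{ij}\otimes\mathrm{id})\zeta\|_2.$$
Let $s\ne t$. If $(i,j)$ is not bad, then one of the vectors $p_i\zeta_sq_j$, $p_i\zeta_tq_j$ is zero. By (\ref{bad}) and the Cauchy--Schwarz inequality, the bad pairs contribute at most $\eps$ to $\Delta_{\cl P,\cl Q}(\zeta_s,\zeta_t)$. Hence $\Delta_{\cl P,\cl Q}(\xi_s,\xi_t)<3\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{simple}]
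We first show that, given $x,y\in M$ and $\eps>0$, every partition $\cl P_0$ has a refinement $\cl P'$ with $\Delta_{\cl P'}(x,y)<\eps$.

Choose a masa $A_0\supset\cl P_0$, and an increasing sequence of partitions which refine $\cl P_0$ and generate $A_0$. Along this sequence, both $\sum_{p\in\cl P}pxp$ and the conditional expectation of $x$ onto the span of $\cl P$ converge in $\|\cdot\|_2$ to the conditional expectation of $x$ onto $A_0$. The same is true for $y$. Since $\Delta_{\cl P}$ vanishes on the span of $\cl P$, some member $\cl P$ of the sequence satisfies
\begin{equation}\label{diagonal}
\sum_{p\in\cl P}\|pxp\wedge pyp\|<\eps/2.
\end{equation}
For any refinement $\cl P'$ of $\cl P$,
$$\Delta_{\cl P'}(x,y)=\sum_{p,q\in\cl P}\Delta_{\cl P'}(pxq,pyq).$$
The terms with $p=q$ have sum less than $\eps/2$, by (\ref{diagonal}). We make the other terms small one at a time, using the fact that further refinement does not increase them.

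Fix $p\ne q$ in $\cl P$. Suppose that the current refinement splits $p$ into $p_1,\dots,p_r$ and $q$ into $q_1,\dots,q_r$. Choose partial isometries $v_a,w_b$ with
$$v_a^*v_a=p_a,\qquad w_bw_b^*=q_b,\qquad v_av_a^*=w_b^*w_b=p_1.$$
The factor $p_1Mp_1$ is McDuff. Apply Lemma \ref{mixed} there to the elements $v_axw_b$ and $v_ayw_b$, obtaining partitions $\cl P_1,\cl Q_1$ of cardinality $m$. Refine each $p_a$ by $v_a^*\cl P_1v_a$, each $q_b$ by $w_b\cl Q_1w_b^*$, and every other projection arbitrarily into $m$ equal parts. These prescriptions are compatible because $p\ne q$. They make the term indexed by $(p,q)$ as small as we wish. This proves the assertion.

Now run through the pairs $(x,y)$ from a countable $\|\cdot\|_2$-dense subset of $M$, taking each pair infinitely often and letting $\eps$ tend to zero. We obtain an increasing sequence of partitions $\cl P_n$ such that
\begin{equation}\label{limit}
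\Delta_{\cl P_n}(\xi,\eta)\to0\qquad(\xi,\eta\in L^2(M)).
\end{equation}
Let $A$ be the abelian algebra generated by these partitions, and let $\fk B$ be generated by $A\otimes A^\op$. Suppose that $\fk B'$ is not abelian. Then it contains a nonzero partial isometry $v$ whose initial and final spaces are orthogonal. Let $\xi$ be a unit vector in the initial space, and let $\eta=v\xi$. For all $p,q\in\cl P_n$, the vectors $p\xi q$ and $p\eta q$ are orthogonal and have the same norm. Thus $\Delta_{\cl P_n}(\xi,\eta)=1$ for every $n$, contrary to (\ref{limit}).

Therefore $\fk B'=\fk B$. If $a\in A'\cap M$, then left multiplication by $a$ lies in $\fk B$, so that $a\in\fk B1\subset L^2(A)$. Hence $A$ is a masa, and it is simple.

Finally, White's theorem \cite[Corollary 6.2]{Wh} states that a McDuff factor with a simple masa has a masa with any given nonempty Puk\'anszky invariant. This gives the second assertion.
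\end{proof}

\bigskip

\section{The Puk\'anszky invariant}

We use two published results. The first is due to Popa \cite[Theorem 1.1]{P2}, and the second to Hayes \cite[Section 1]{Hay}.

\begin{proposition}\label{coarse}
Every $\tto$ factor $M$ has a hyperfinite subfactor $R$ such that the action of $R\otimes R^\op$ on $L^2(M)\ominus L^2(R)$ extends to a normal representation of $R\vtimes R^\op$.
\end{proposition}

\begin{proposition}\label{hayes}
Let $D$ be a diffuse hyperfinite subalgebra of a $\tto$ factor $M$. Suppose that $M$ is generated by a subset whose closed $D$-$D$ span is disjoint from the coarse bimodule. Then the $1$-bounded entropy of $M$ is not positive, and $M$ is not a free group factor.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{values}]
Let $S\subset\bb N\cup\{\infty\}$ contain $\infty$. Choose $R\subset M$ by Proposition \ref{coarse}, and write $R=R_1\vtimes R_2$ with both factors of type $\tto$. By \cite{Wh} there are masas $A_i\subset R_i$ with $\Puk(A_1)=S$ and $\Puk(A_2)=\{\infty\}$. Put $A=A_1\vtimes A_2$. The bimodule $L^2(M)$ is the direct sum of
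$$L^2(R_1)\otimes L^2(A_2),\qquad L^2(R_1)\otimes\big(L^2(R_2)\ominus L^2(A_2)\big),\qquad L^2(M)\ominus L^2(R).$$
The first summand is exactly the space of $A_2$-central vectors. It follows that $A$ is a masa of $M$, and that the projection onto this summand belongs to $\fk B$. After the removal of $L^2(A)$, this summand contributes the set $S$ to $\Puk(A)$. The second summand has uniform multiplicity $\infty$, by the choice of $A_2$. So does the third, since the commutant of $\fk B$ there contains the commutant of $R\vtimes R^\op$, which is a factor of type $\mathrm{II}$. Thus $\Puk(A)=S\cup\{\infty\}=S$.

Next suppose that $M$ is not tight, and let $A$ be any masa of $M$. By Proposition \ref{finite}, $L^2(M)$ contains an infinite multiple of the coarse $A$-$A$ bimodule. This is orthogonal to $L^2(A)$, because $A$ is diffuse. Hence $\fk B'(1-e_A)$ is not finite, and $\infty\in\Puk(A)$.

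Finally, suppose that $M$ is tight, and write $M=M_2(\bb C)\otimes N$. Condition (c) of Theorem \ref{tight} passes to $N$, so $N$ has subalgebras $P,Q$ as in (b). The diagonal subalgebra $D=P\oplus Q$ of $M$ is diffuse and hyperfinite. The set $e_{12}\otimes N$ generates $M$, and its closure is a $D$-$D$ bimodule disjoint from the coarse one. The last assertion of the theorem now follows from Proposition \ref{hayes}.
\end{proof}

Combining Theorems \ref{simple} and \ref{values} gives the following.

\begin{corollary}
Let $2\le n\le\infty$. The Puk\'anszky invariants of masas in $\vn(\bb F_n)$ are precisely the sets which contain $\infty$. Those of masas in $\vn(\bb F_n)\vtimes R$ are all the nonempty subsets of $\bb N\cup\{\infty\}$.
\end{corollary}

\begin{remark}
A factor with a simple masa is tight, by Proposition \ref{finite}. The converse is not proved here: Lemma \ref{mixed} uses the McDuff property to supply the vector $\Omega_{\cl Z}$. Thus the existence of a simple masa is left open for general factors with property Gamma, and for the lattices in Corollary \ref{examples}(3). Nor have we decided whether $\vn(\Gamma)$ is tight when $\Gamma$ is a uniform lattice of higher rank, as in \cite{RS}. By Theorem \ref{values}, a negative answer would determine all the Puk\'anszky invariants in that factor.
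\end{remark}

\end{document}
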